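\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
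\newcommand{\ini}{\mathrm{in}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ul}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dvrg}{div}
\DeclareMathOperator{\sgn}{sgn}

\title[Entropy solutions for rough fluxes]{Entropy solutions for rough fluxes and nonlinear transport/conservation laws with noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Brownian transport noise makes nonlinear scalar conservation laws well-posed, in every dimension, for fluxes with no regularity in time and space beyond a bound on the divergence. The flux may be square integrable with integrable divergence, or bounded with a divergence that is a measure. Given an invariant interval, entropy solutions exist, are unique, and are stable under viscosity and under approximation of the flux. Without noise, this fails for both kinds of flux. We obtain a similar result for nonlinear transport equations. The main step is a gradient estimate for two-point correlation functions which is uniform near the diagonal. The exponent $2$ in time cannot be lowered. For two concave fluxes joined at an interface we also find the zero-noise limit, which in general is not the vanishing viscosity solution.
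\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a Brownian motion in $\R^d$ with completed natural filtration $(\F_t)$, and put $Q=(0,T)\times\R^d$. Given a Borel function $F=F(t,x,\xi)\colon Q\times[0,1]\to\R^d$ of class $C^4$ in $\xi$, we study two nonlinear equations. The first is the stochastic conservation law (SCL)
\begin{equation}\label{eq:scl}
du+\dvrg\bigl(F(t,x,u)\bigr)\,dt+\nabla u\circ dW_t=0,\qquad u_{t=0}=u_\ini .
\end{equation}
The second, with $b\coloneqq\partial_\xi F$, is the stochastic transport equation (STE)
\begin{equation}\label{eq:ste}
du+b(t,x,u)\cdot\nabla u\,dt+\nabla u\circ dW_t=0,\qquad u_{t=0}=u_\ini .
\end{equation}
Initial data are arbitrary measurable functions with values in $[0,1]$, and solutions take values in the same interval. For $0\le j\le4$ and $\xi\in[0,1]$ we assume
\begin{align}
|\partial_\xi^jF(\cdot,\xi)|&\le\Lambda, & &\Lambda\in L^2_tL^2_x+L^2_tL^\infty_x, \label{eq:h1}\tag{H1}\\
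|\dvrg_x\partial_\xi^jF(\cdot,\xi)|&\le\mu, & &\sup_{z\in\R^d}\mu\bigl((0,T)\times B_1(z)\bigr)<\infty, \label{eq:h2}\tag{H2}
\end{align}
where $\mu=\mu_t(dx)\,dt$ is a measure on $Q$. As part of \eqref{eq:h2}, we require that \emph{either $\mu$ is absolutely continuous or $\Lambda$ is bounded}. For the SCL we also need the usual condition for invariance of $[0,1]$:
\begin{equation}\label{eq:h3}\tag{H3}
\dvrg_xF(\cdot,0)\le0\le\dvrg_xF(\cdot,1).
\end{equation}

One example is $F=v(t,x)a(\xi)$ with an arbitrary divergence-free $v\in L^2(Q)$, as in the Buckley--Leverett equation with a velocity of finite energy. Another is a finite sum $F=\sum_jv_j(x)a_j(\xi)$ with $v_j\in L^\infty\cap BV$ and $a_j(0)=a_j(1)=0$. This is a conservation law with discontinuous flux, with no restriction on the geometry of the discontinuities.

\subsection{Main results}

Entropy solutions are defined through the kinetic formulation (Definition~\ref{def:solution}). They are strong in the probabilistic sense.

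\begin{theorem}\label{thm:scl}
Assume \eqref{eq:h1}--\eqref{eq:h3}.
\begin{enumerate}
\item[(i)] For every $u_\ini$, the SCL \eqref{eq:scl} has a unique entropy solution $u$. Any two entropy solutions satisfy
\begin{equation}\label{eq:contraction}
\E\int_{\R^d}(u^1_t-u^2_t)_+\,dx\le\int_{\R^d}(u^1_\ini-u^2_\ini)_+\,dx\qquad\text{for a.e.\ }t.
\end{equation}
\item[(ii)] Let $F^n$ satisfy \eqref{eq:h1}--\eqref{eq:h2}, with the norms of $\Lambda^n$ and $\mu^n$ displayed there bounded uniformly in $n$. Suppose that $F^n\to F$ in $L^2_\loc([0,T]\times\R^d\times[0,1])$, that $u_\ini^n\to u_\ini$ in $L^1_\loc$, and that $0\le\nu_n\to0$. Let $u^n$ be entropy solutions for these data, with $\nu_n\Delta u^n\,dt$ added to the right-hand side of the equation. Then
\begin{equation}\label{eq:convergence}
\lim_{n\to\infty}\E\int_0^T\!\!\int_{B_R}|u^n-u|\,dx\,dt=0\qquad\text{for all }R>0.
\end{equation}
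\end{enumerate}
\end{theorem}

Thus the limit depends neither on how the flux is smoothed nor on the ratio between smoothing and viscosity. No genuine nonlinearity is assumed. For the STE, \eqref{eq:h3} is replaced by a one-sided bound on the divergence.

\begin{theorem}\label{thm:ste}
Assume \eqref{eq:h1}--\eqref{eq:h2} with $\Lambda\in L^2_tL^\infty_x$ and $\mu$ absolutely continuous. Suppose that for all $\xi\in[0,1]$,
\[
\dvrg_xb(\cdot,\xi)\le V\in L^q_tL^p_x,\qquad \frac2q+\frac dp\le2,\quad 1<p\le\infty,\quad 1\le q<\infty .
\]
Then the STE \eqref{eq:ste} has a unique entropy solution for every $u_\ini$. It is stable as in Theorem~\ref{thm:scl}(ii), for approximations with absolutely continuous $\mu^n$.
\end{theorem}

Both theorems are proved in Sec.~\ref{sec:proofs}. They fail if square integrability in time is weakened, even for linear equations.

\begin{proposition}\label{prop:sharp}
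Let $d=2$, $1\le q<2$ and $0<\alpha<2/q-1$. There are a smooth $u_\ini$ and bounded, divergence-free fields $b^n(t,x)$, smooth in $x$ and convergent in $L^q_tC^{0,\alpha}_x$, such that no subsequence of the solutions $u^n$ of \eqref{eq:ste} converges in the sense of \eqref{eq:convergence}.
\end{proposition}

The last result concerns the solution that the noise selects as it is turned off. Let $d=1$, and let $F_\pm\in C^4([0,1])$ be strictly concave with $F_\pm(0)=F_\pm(1)=0$. Put $F_0=\min(F_-,F_+)$, $M=\max|F_\pm'|$ and
\[
L(x,v)=\max_{\xi\in[0,1]}\bigl(F_{\sgn x}(\xi)-\xi v\bigr).
\]

\begin{theorem}\label{thm:zero}
Let $F(x,\cdot)=F_\pm$ for $\pm x>0$, and let $u^\sigma$ be the entropy solution of \eqref{eq:scl} with $\sigma W$ in place of $W$. As $\sigma\downarrow0$, $u^\sigma$ converges in the sense of \eqref{eq:convergence} to $\partial_xU$, where
\begin{equation}\label{eq:value}
U(t,x)=\sup\Bigl\{\int_0^{y(0)}u_\ini(x')\,dx'-\int_0^tL(y,\dot y)\,dr;\ y(t)=x,\ |\dot y|\le M\Bigr\}.
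\end{equation}
\end{theorem}

The flux through the interface is therefore limited by $\max F_0$. Vanishing viscosity can give a different answer; see Remark~\ref{rem:viscosity}.

\subsection{Background and approach}

F.~Flandoli, M.~Gubinelli and E.~Priola \cite{FGP} showed that transport noise restores uniqueness for the linear transport equation with H\"older drift. M.~C.~{\O}rke \cite{Orke}, whose paper is our starting point, treated the linear transport and continuity equations for drifts in $L^q_tC^{0,\alpha}_x$ with $q\ge2$. Both papers use a stochastic flow of diffeomorphisms. Rougher drifts have been reached by Wiener chaos \cite{Maurelli} and by duality \cite{BFGM}. These methods use linearity and do not apply once shocks form.

The extension to a velocity that depends on $u$ was singled out in \cite{FGP} as a major next step. The noise cannot help a translation invariant equation, since it is removed by the shift $x\mapsto x+W_t$. For scalar laws, the question is whether it compensates for roughness in $x$ as well as it does in the linear case.

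The closest result is due to B.~Gess and M.~Maurelli \cite{GM}. They proved well-posedness of \eqref{eq:ste} for bounded autonomous $b$ which is $W^{1,1}_\loc$ in $x$ and has divergence in $L^1\cap L^p$, $p>d$. Following \cite{AF}, they remove the commutator by the deterministic lemma of DiPerna and Lions \cite{DL}, and use the noise afterwards to handle the unbounded divergence. This excludes general H\"older fields, as well as fields with jumps. Equations in divergence form and the zero-noise limit are left there for future work. (A linear drift with a nonlinear noise is treated in \cite{GS}.) Here the noise itself controls the commutator, so no derivative in $x$ other than the divergence is needed.

The deterministic equations are ill-posed under our hypotheses. Bounded divergence-free fields allow nonuniqueness \cite{Depauw}, and even for H\"older fields neither mollification nor viscosity selects a solution \cite{CCS}. A single jump in the flux can give infinitely many $L^1$-contractive semigroups \cite{AMG,AKR}, so an interface condition has to be chosen. For the multidimensional theory with such conditions, see \cite{CDDG,Mitrovic}.

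Two limitations should be noted. We ask for four derivatives in $\xi$, a number we have not tried to optimize, while \cite{GM} requires no smoothness of $b$ in $\xi$. Also, the linear results of \cite{Orke} need no condition on the divergence. We use \eqref{eq:h2} already to write down the entropy inequalities, and we do not know whether it can be removed.

Our framework is standard: the doubling of variables of Kruzhkov \cite{Kruzhkov} in kinetic form \cite{LPT,Dalibard,DV}, applied to measure-valued solutions \cite{DiPerna}. The function $g=\E[\one_{\xi<u^1(t,x)}\one_{\xi'\ge u^2(t,x')}]$ solves an equation with the diffusion $\frac12(\nabla_x+\nabla_{x'})^2$, which acts only parallel to the diagonal $x=x'$. Testing with an approximate identity $\kappa^\eps(x'-x)$ produces the commutator
\[
\int g\,\bigl(b(x')-b(x)\bigr)\cdot\nabla\kappa^\eps(x'-x).
\]
We move the difference quotient from $b$ onto $g$, as one does for uniformly parabolic equations \cite{LBL}. It becomes a derivative parallel to the diagonal, which is the one direction that the noise controls.

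An energy estimate for this derivative involves the commutator again, with a different kernel, as well as the entropy dissipation. We find a family of kernels which is closed under this operation. The largest weighted gradient norm $A$ in the family satisfies $A^2\le C(1+A)$, uniformly in $\eps$. The singular part of the divergence is then handled by a corrector, in the manner of the It\^o--Tanaka trick of \cite{FGP}.

The proof of Theorem~\ref{thm:zero} draws on the control problems with an interface studied in \cite{BBC,IM}. A zero-noise limit for a linear example was computed in \cite{AF0}.

\subsection{Outline}

Solutions are defined in Sec.~\ref{sec:prelims}. Sec.~\ref{sec:twopoint} contains the uniform gradient estimate. In Sec.~\ref{sec:wellposed} we derive a Kato inequality from it and prove Theorems~\ref{thm:scl} and~\ref{thm:ste} and Proposition~\ref{prop:sharp}. Sec.~\ref{sec:zero} treats the zero-noise limit. An elementary energy inequality is proved in Appendix~\ref{app}.

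\subsection{Notation}

We write $\jp{x}=(1+|x|^2)^{1/2}$, $\cL=\partial_t+\frac12\Delta$ and $\bar f=1-f$. The operators $\nabla,\dvrg,\Delta$ act in $x$, and $\rho^\lambda$ is an even standard mollifier, in $x$ unless stated otherwise. The norm of $L^p(Q)$ is $\norm{\cdot}_p$, and
\[
\ul{w}=\sup_{z\in\R^d}\norm{w}_{L^2((0,T)\times B_1(z))}.
\]
Integrals without a specified measure are Lebesgue integrals in all variables. Constants may depend on $d$, $T$, the bounds on $\Lambda$ and $\mu$, and the radius (but not the centre) of a ball containing the spatial support of a test function.

\section{Preliminaries}\label{sec:prelims}

\subsection{The flux}

By higher order reflection and a cutoff, we extend $F$ to a $2\pi$-periodic function of $\xi\in\R$. This operation is linear and acts only in $\xi$, so it preserves \eqref{eq:h1}--\eqref{eq:h2} up to constants. Then $F=\sum_{l\in\Z}F_le^{\ii l\xi}$ and $b=\sum_lb_le^{\ii l\xi}$, where
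\begin{equation}\label{eq:fourier}
b_l=\ii lF_l,\qquad |F_l|\le C\jp{l}^{-4}\Lambda,\qquad|\dvrg F_l|\le C\jp{l}^{-4}\mu .
\end{equation}
To treat both equations at once, we put
\[
(\gamma,s)=(\dvrg F,0)\quad\text{for the SCL},\qquad(\gamma,s)=(0,\dvrg b)\quad\text{for the STE}.
\]
Here $\gamma$ is a measure on $Q\times\R$ with $|\gamma|\le C\mu\otimes d\xi$. For the STE we always take $\mu$ absolutely continuous, so $s$ is a function. In both cases
\begin{equation}\label{eq:structure}
\dvrg b=\partial_\xi\gamma+s .
\end{equation}

\subsection{Kinetic functions and traces}

A \emph{kinetic function} is a progressively measurable $f\colon\Omega\times Q\times\R\to[0,1]$ which is nonincreasing in $\xi$, equal to $1$ for $\xi<0$ and equal to $0$ for $\xi>1$. A \emph{trace} $f^*$ of $f$ is a weak-$*$ limit of $f*\rho^\lambda$ in $L^\infty(\P\otimes\mu\otimes d\xi)$ along some sequence $\lambda\to0$. Traces exist by compactness and take values in $[0,1]$. If $\mu$ is absolutely continuous, then $f^*=f$.

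\begin{lemma}\label{lem:trace}
Let $Y(\omega,t,x,\xi)$ be measurable, Lipschitz in $x$ and supported in a fixed bounded set, with $|Y|+|\nabla Y|$ bounded by an integrable random variable. If $w=\E\int fY\,d\xi$ satisfies $\nabla w\in L^2(Q)$, then for every trace and every $l$,
\[
\E\int f^*Y\,d\xi\,d(\dvrg F_l)=-\int F_l\cdot\nabla w .
\]
The same holds for $\bar f$ and $\bar f^*=1-f^*$.
\end{lemma}

\begin{proof}
The function $\E\int(f*\rho^\lambda)Y\,d\xi$ differs from $w*\rho^\lambda$ by $O(\lambda)$, uniformly. The integral of $w*\rho^\lambda$ against $\dvrg F_l$ is $-\int F_l\cdot(\nabla w*\rho^\lambda)$. Let $\lambda\to0$.
\end{proof}

\subsection{Entropy solutions}

\begin{definition}\label{def:solution}
Let $f_\ini=\one_{\xi<u_\ini}$. A kinetic function $f$ is a \emph{generalized solution} if there are a trace $f^*$ and a random nonnegative Radon measure $m$ on $[0,T)\times\R^d\times[0,1]$ such that
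\begin{multline}\label{eq:kinetic}
\int f_\ini\varphi(0)+\int f\,(\cL\varphi+b\cdot\nabla\varphi+s\varphi)-\int f^*\partial_\xi\varphi\,d\gamma\\
+\int_0^T\Bigl(\int f_t\nabla\varphi_t\,dx\,d\xi\Bigr)\cdot dW_t=\int\partial_\xi\varphi\,dm
\end{multline}
a.s., for each $\varphi\in C_c^\infty([0,T)\times\R^d\times\R)$. We call $u$ an \emph{entropy solution} if $\one_{\xi<u}$ is a generalized solution. For the equation with viscosity $\nu$, replace $\cL$ by $\cL+\nu\Delta$.
\end{definition}

For absolutely continuous $\mu$, this is the usual kinetic form of the entropy inequalities, written with It\^o integrals as in \cite{GM}. For singular $\mu$, the only addition is that the product $f\gamma$ is defined by mollification. Test functions which do not depend on $\xi\in[0,1]$ give the weak form of the equation. By \eqref{eq:structure}, the definition does not depend on the extension of $F$, and the constant $1$ satisfies \eqref{eq:kinetic} with initial value $1$ and $m=0$. Hence $\bar f$ satisfies \eqref{eq:kinetic} with $\bar f_\ini$ and $-m$.

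Taking $\varphi=\phi(t,x)a(\xi)$, with $a'=1$ on $[0,1]$ and $\phi$ a cutoff, we find
\begin{equation}\label{eq:mass}
\sup_z\E\bigl[m([0,T)\times B_1(z)\times[0,1])^2\bigr]\le C .
\end{equation}
Equation \eqref{eq:kinetic} also shows that $m$ is adapted, and that $\int f_t\varphi\,dx\,d\xi$ agrees for a.e.\ $t$ with a c\`adl\`ag semimartingale. By weak-$*$ compactness, we may therefore take $t\mapsto f_t$ weak-$*$ c\`adl\`ag, with $f_{0-}=f_\ini$ (compare \cite{DV}). For a.e.\ $x$, $\pi_{t,x}=-\partial_\xi f_t(x,\cdot)$ is a probability measure, and so is $\pi_{t-,x}$.

\section{Parabolic estimates for two-point functions}\label{sec:twopoint}

Throughout this section \eqref{eq:h1}--\eqref{eq:h2} hold, and $f^1,f^2$ are generalized solutions of the same inviscid equation. We write $y=(x,\xi)$, $y'=(x',\xi')$ and
\[
g(t,y,y')=\E\bigl[f^1_t(y)\bar f^2_t(y')\bigr].
\]
The variable $t$ is often suppressed.

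\subsection{Doubling of variables}

For $K\in C_c^\infty([0,T)\times\R^{2d+2})$ we have
\begin{multline}\label{eq:doubled}
0=\int g_\ini K(0)+\int g\,\bigl(\partial_tK+\tfrac12(\nabla_x+\nabla_{x'})^2K\bigr)\\
+\int g\,\bigl(b(y)\cdot\nabla_xK+b(y')\cdot\nabla_{x'}K+(s(y)+s(y'))K\bigr)+\cJ(K)+\cM(K),
\end{multline}
where
\begin{align*}
\cJ(K)&=-\E\int f^{1*}(y)\bar f^2(y')\,\partial_\xi K\,\gamma(dt,dy)\,dy'\\
&\qquad-\E\int f^1(y)\bar f^{2*}(y')\,\partial_{\xi'}K\,dy\,\gamma(dt,dy'),\\
\cM(K)&=-\E\int\bar f^2_t(y')\,\partial_\xi K\,m^1(dt,dy)\,dy'+\E\int f^1_{t-}(y)\,\partial_{\xi'}K\,dy\,m^2(dt,dy').
\end{align*}
For tensor products this is the expectation of It\^o's product formula. The covariation of the stochastic integrals gives $\nabla_x\cdot\nabla_{x'}K$, and common jumps are accounted for by using $\bar f^2_t$ in one term and $f^1_{t-}$ in the other. General $K$ follow by density and \eqref{eq:mass}.

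Fix $0<\eps<1$ and put $\delta=\eps^{2/3}$. For $\theta\in[0,1]$ we use the variables
\[
\zeta=\frac{x'-x}\eps,\qquad x_\theta=x+\theta(x'-x),\qquad\eta=\xi'-\xi,\qquad\hat\xi=\frac{\xi+\xi'}2 .
\]
For a multi-index $\beta$, let $\kappa_\beta(\zeta)=c_d\,\zeta^\beta\jp{\zeta}^{-d-2-|\beta|}$, where $c_d$ is such that $\int\kappa_0=1$. Then
\begin{gather}
|\kappa_\beta|\le\kappa_0,\qquad\jp{\zeta}|\nabla\kappa_\beta|\le C(1+|\beta|)\kappa_0,\label{eq:kernelbound}\\
\zeta^i\partial_j\kappa_\beta=\beta_j\,\kappa_{\beta+e_i-e_j}-(d+2+|\beta|)\,\kappa_{\beta+e_i+e_j}.\label{eq:closed}
\end{gather}
Call a complex-valued $\psi\in C_c^\infty(-\delta,\delta)$ \emph{admissible} if $|\psi|\le1/\delta$. For $k\in\Z$, admissible $\psi$ and $\phi\in C_c^\infty([0,T)\times\R^d)$, we take
\begin{equation}\label{eq:K}
K=\phi(t,x_\theta)\,\eps^{-d}\kappa_\beta(\zeta)\,e^{\ii k\hat\xi}\psi(\eta),\qquad n\coloneqq1+|k|+|\beta| .
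\end{equation}

For fixed $\zeta$, the support of $\phi$ confines $x$ and $x'$ to balls of fixed radius. All integrals below are estimated first for fixed $\zeta$, using the uniformly local bounds on $\Lambda$, $\mu$ and $m^j$, and then integrated using \eqref{eq:kernelbound}. Only $\xi,\xi'\in[-1,2]$ contribute, because $f^1$ vanishes for $\xi>1$ and $\bar f^2$ vanishes for $\xi'<0$. In particular, \eqref{eq:K} is allowed in \eqref{eq:doubled}, by truncation.

For any integrable $\kappa$ and $\psi$, define the two-point function
\[
G^\theta[\kappa,k,\psi](t,z)=\int g\bigl(t,z-\theta\eps\zeta,\xi,\,z+(1-\theta)\eps\zeta,\xi'\bigr)\,\kappa(\zeta)e^{\ii k\hat\xi}\psi(\eta)\,d\zeta\,d\xi\,d\xi' .
\]
It is bounded by $C\norm{\kappa}_{L^1}$ if $\psi$ is admissible. If $\zeta\kappa$ is also integrable, differentiation in $\theta$ gives, in the sense of distributions,
\begin{equation}\label{eq:shift}
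G^1[\kappa,k,\psi]-G^0[\kappa,k,\psi]=-\eps\sum_i\int_0^1\partial_iG^\tau[\zeta^i\kappa,k,\psi]\,d\tau .
\end{equation}

We also need the commutator
\[
\cC(K)=\int g\,\phi(x_\theta)\,\bigl(b(y')-b(y)\bigr)\cdot\eps^{-d-1}\nabla\kappa_\beta(\zeta)\,e^{\ii k\hat\xi}\psi(\eta),
\]
the nonnegative dissipation measure
\[
\mathfrak D=\E\bigl[m^1(dt,dy)\,\pi^2_{t,x'}(d\xi')\,dx'+m^2(dt,dy')\,\pi^1_{t-,x}(d\xi)\,dx\bigr],
\]
and its size near the diagonal,
\[
\cD=\sup_{\theta,z}\int\one_{B_1(z)}(x_\theta)\,\eps^{-d}\kappa_0(\zeta)\,\delta^{-1}\one_{|\eta|<\delta}\,d\mathfrak D .
\]
By \eqref{eq:mass}, $\cD\le C/\delta$.

\begin{lemma}\label{lem:equation}
Let $K$ be as in \eqref{eq:K} and $G=G^\theta[\kappa_\beta,k,\psi]$. Then
\begin{gather}
\Bigl|\int G\,\cL\phi+\cC(K)-\int K\,d\mathfrak D\Bigr|\le C\bigl(n\norm{\phi}_\infty+\norm{\nabla\phi}_p\bigr),\label{eq:Geq}\\
\Bigl|\int G\,\cL\phi\Bigr|\le C\bigl((n+\cD)\norm{\phi}_\infty+\norm{\nabla\phi}_p+n\eps^{-1}\norm{\phi}_p\bigr)\label{eq:crude}
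\end{gather}
for $p=2$, and also for $p=1$ if $\Lambda$ is bounded. In particular, $\ul{\nabla G}^2\le Cn/\eps$.
\end{lemma}

\begin{proof}
The second term of \eqref{eq:doubled} is $\int G\,\cL\phi$. The initial term and the terms with $s$ are $O(\norm{\phi}_\infty)$. The terms with $b$ give $\cC(K)$ when the derivative falls on $\kappa_\beta$, and $O(\norm{\nabla\phi}_p)$ when it falls on $\phi$.

Since $(\partial_\xi+\partial_{\xi'})K=\ii kK$, integration by parts gives
\begin{equation}\label{eq:parts}
\begin{aligned}
\int\bar f^2\,\partial_\xi K\,d\xi'&=\ii k\int\bar f^2K\,d\xi'+\int K\,\pi^2(d\xi'),\\
\int f^1\,\partial_{\xi'}K\,d\xi&=\ii k\int f^1K\,d\xi-\int K\,\pi^1(d\xi).
\end{aligned}
\end{equation}
With \eqref{eq:mass} and $\norm{\psi}_{L^1}\le2$, this yields
\begin{equation}\label{eq:M}
\cM(K)=-\int K\,d\mathfrak D+O(|k|\norm{\phi}_\infty).
\end{equation}
In $\cJ(K)$, the expressions \eqref{eq:parts} are integrated once more against Lebesgue measure in the remaining kinetic variable, because $|\gamma|\le C\mu\otimes d\xi$. Hence $|\cJ(K)|\le Cn\norm{\phi}_\infty$, which proves \eqref{eq:Geq}.

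For \eqref{eq:crude}, use $|\cC(K)|\le Cn\eps^{-1}\norm{\phi}_p$ and $|\int K\,d\mathfrak D|\le C\cD\norm{\phi}_\infty$. The last assertion follows from Lemma~\ref{lem:cacc}.
\end{proof}

\subsection{The commutator and the uniform estimate}

\begin{lemma}\label{lem:comm}
Let $K$ be as in \eqref{eq:K}, with $\psi$ even. Then
\[
\cC(K)=\sum_{l\in\Z}(\cC_l+\cR_l)+O(n\eps^{1/3}\norm{\phi}_\infty),
\]
where
\begin{align*}
\cC_l&=-\sum_{i,j}\int_0^1\!\!\int_Q\phi\,b_l^j\,\partial_iG^\tau[\zeta^i\partial_j\kappa_\beta,k+l,\psi]\,dx\,dt\,d\tau,\\
\cR_l&=\int g\,\bigl[(\phi(x_\theta)-\phi(x'))b_l(x')-(\phi(x_\theta)-\phi(x))b_l(x)\bigr]\cdot\frac{\nabla\kappa_\beta(\zeta)}{\eps^{d+1}}\,e^{\ii(k+l)\hat\xi}\psi(\eta).
\end{align*}
Moreover, $|\cR_l|\le Cn\jp{l}^{-3}\norm{\nabla\phi}_2$.
\end{lemma}

\begin{proof}
By Taylor's formula, $b(y')-b(y)$ equals
\[
b(x',\hat\xi)-b(x,\hat\xi)+\frac\eta2\bigl(\partial_\xi b(x',\hat\xi)+\partial_\xi b(x,\hat\xi)\bigr)+O\bigl(\eta^2(\Lambda(x)+\Lambda(x'))\bigr).
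\]
Since $\int\eta\psi(\eta)\,d\eta=0$, we may subtract $g(x,\hat\xi,x',\hat\xi)$ from $g$ in the term that is linear in $\eta$. As $f^1$ and $f^2$ are monotone,
\[
\int\bigl|g(x,\hat\xi-\tfrac\eta2,x',\hat\xi+\tfrac\eta2)-g(x,\hat\xi,x',\hat\xi)\bigr|\,d\hat\xi\le|\eta| .
\]
The linear and quadratic terms therefore contribute $O(n\delta^2\eps^{-1}\norm{\phi}_\infty)$ to $\cC(K)$, and $\delta^2/\eps=\eps^{1/3}$.

Expand $b(x',\hat\xi)-b(x,\hat\xi)$ in its Fourier series. After subtracting $\cR_l$, the $l$-th term contains the factor $(\phi b_l)(x')-(\phi b_l)(x)$. It thus equals
\[
\frac1\eps\sum_j\int_Q\phi\,b_l^j\,\bigl(G^1-G^0\bigr)[\partial_j\kappa_\beta,k+l,\psi],
\]
which is $\cC_l$ by \eqref{eq:shift}. The derivatives in $\cC_l$ are locally square integrable by \eqref{eq:closed} and Lemma~\ref{lem:equation}. The bound on $\cR_l$ follows from \eqref{eq:fourier}, \eqref{eq:kernelbound} and $\norm{\phi(\cdot+a)-\phi}_2\le|a|\norm{\nabla\phi}_2$.
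\end{proof}

\begin{proposition}[Uniform gradient estimate]\label{prop:uniform}
There is a constant $C$, independent of $\eps$, such that $\cD\le C$ and
\[
\ul{\nabla G^\theta[\kappa_\beta,k,\psi]}\le C(1+|k|+|\beta|)
\]
for all $\theta,\beta,k$ and all even admissible $\psi$.
\end{proposition}

\begin{proof}
Let $A$ be the supremum of $\ul{\nabla G^\theta[\kappa_\beta,k,\psi]}/(1+|k|+|\beta|)$ over these parameters. It is finite by Lemma~\ref{lem:equation}. From \eqref{eq:closed} and \eqref{eq:fourier},
\[
|\cC_l|\le Cn\jp{l}^{-3}(n+|l|+2)A\norm{\phi}_\infty\le Cn^2\jp{l}^{-2}A\norm{\phi}_\infty .
\]
Lemma~\ref{lem:comm} then gives
\begin{equation}\label{eq:commbound}
|\cC(K)|\le Cn^2(1+A)\norm{\phi}_\infty+Cn\norm{\nabla\phi}_2 .
\end{equation}

First take $k=0$, $\beta=0$ and $\psi\ge0$ in \eqref{eq:Geq}. Let $\phi$ be the product of a nonincreasing cutoff in time and a nonnegative cutoff equal to $1$ on $B_1(z)$. Then $K\ge0$ and $|\int G\,\cL\phi|\le C$, so $\int K\,d\mathfrak D\le C(1+A)$. Let $\psi$ increase to $\delta^{-1}\one_{(-\delta,\delta)}$ and the time cutoff to $\one_{[0,T)}$. We obtain
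\[
\cD\le C(1+A).
\]

Inserting this and \eqref{eq:commbound} into \eqref{eq:Geq}, now for general parameters, we get
\[
\Bigl|\int G\,\cL\phi\Bigr|\le Cn^2(1+A)\norm{\phi}_\infty+Cn\norm{\nabla\phi}_2 .
\]
By Lemma~\ref{lem:cacc}, $\ul{\nabla G}^2\le Cn^2(1+A)$. Dividing by $n^2$ and taking the supremum gives $A^2\le C(1+A)$. Hence $A\le C$.
\end{proof}

\section{Well-posedness}\label{sec:wellposed}

\subsection{The Kato inequality}

With $f^1,f^2$ as above, put
\[
h(t,x,\xi)=\E\bigl[f^1_t\bar f^2_t\bigr](x,\xi),\qquad h_l=\int he^{\ii l\xi}\,d\xi,\qquad h_\ini=(u^1_\ini-u^2_\ini)_+ .
\]
For entropy solutions, $h_0=\E(u^1-u^2)_+$.

\begin{proposition}\label{prop:kato}
Assume \eqref{eq:h1}--\eqref{eq:h2}. Then $\ul{\nabla h_l}\le C\jp{l}$, and
\begin{equation}\label{eq:kato}
\int h_\ini\,\phi(0)+\int h\,(\cL\phi+b\cdot\nabla\phi+s\phi)\ge0
\end{equation}
for all nonnegative $\phi\in C_c^\infty([0,T)\times\R^d)$.
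\end{proposition}

\begin{proof}
Translations are continuous in $L^1$. So for integrable $\kappa$ and admissible $\psi=\psi_\eps$ with $\int\psi_\eps\to c$, we have
\begin{equation}\label{eq:limit}
G^\theta[\kappa,l,\psi_\eps]\to c\,\Bigl(\int\kappa\Bigr)h_l\qquad\text{in }L^1_\loc\text{ as }\eps\to0 .
\end{equation}
If the $\psi_\eps$ are even and $\kappa$ is a linear combination of the $\kappa_\beta$, then by Proposition~\ref{prop:uniform} the gradients converge weakly in $L^2((0,T)\times B_R)$ for all $R$. This gives the bound on $\nabla h_l$.

Let $\psi^\delta\ge0$ be an even admissible standard mollifier. We apply \eqref{eq:doubled} with
\[
K=\phi(t,x)\,\eps^{-d}\kappa_0(\zeta)\,\psi^\delta(\eta),
\]
and from now on let constants depend on $\phi$. By \eqref{eq:M}, $\cM(K)\le0$. Apart from $\cC(K)$, $\cJ(K)$ and $\cM(K)$, all terms converge by continuity of translations. Hence
\begin{equation}\label{eq:prekato}
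\int h_\ini\phi(0)+\int h\,(\cL\phi+b\cdot\nabla\phi+2s\phi)+\limsup_{\eps\to0}\bigl(\cC(K)+\cJ(K)\bigr)\ge0 .
\end{equation}
Define $I=\sum_l\int b_l\cdot\nabla(\phi h_l)$. The series converges absolutely by \eqref{eq:fourier}.

\begin{claim}\label{claim:1}
$\cC(K)\to I$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:1}]
In Lemma~\ref{lem:comm} we have $|\cC_l|+|\cR_l|\le C\jp{l}^{-2}$, so we may treat each $l$ separately. Since $\int\zeta^i\partial_j\kappa_0=-\delta_{ij}$, weak convergence of the gradients gives $\cC_l\to\int\phi\,b_l\cdot\nabla h_l$. Expanding $\phi(x)-\phi(x')$ around $x'$, we find
\[
\cR_l=-\sum_{i,j}\int\partial_i\phi\,b_l^j\,G^1[\zeta^i\partial_j\kappa_0,l,\psi^\delta]+O(\eps)\to\int h_l\,b_l\cdot\nabla\phi .\qedhere
\]
\end{proof}

For the STE, $\cJ=0$, and integration by parts gives $I=-\int hs\phi$. Then \eqref{eq:prekato} is \eqref{eq:kato}. For the SCL, $s=0$, and the next claim completes the proof.

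\begin{claim}\label{claim:2}
For the SCL, $\cJ(K)\to-I$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:2}]
Here $\partial_{\xi'}K=-\partial_\xi K=\phi(x)\eps^{-d}\kappa_0\,\partial_\eta\psi^\delta$. Integrating by parts as in \eqref{eq:parts}, we see that
\begin{equation}\label{eq:one}
\int\Bigl|\int f^1\,\partial_\eta\psi^\delta\,d\xi\Bigr|\,d\xi'=\int\Bigl|\int\bar f^2\,\partial_\eta\psi^\delta\,d\xi'\Bigr|\,d\xi=1 .
\end{equation}
We may thus replace $\phi(x)$ by $\phi(x')$ in the second term of $\cJ(K)$, with an error $O(\eps)$. Next insert $\gamma=\sum_le^{\ii l\xi}\dvrg F_l$. This gives $\cJ(K)=\sum_l\cJ_l+O(\eps)$, with $|\cJ_l|\le C\jp{l}^{-4}$ by \eqref{eq:one}. So we may fix $l$ and let constants depend on it.

Put $\psi^\pm=e^{\pm\ii l\eta/2}\partial_\eta\psi^\delta$. Each is $C/\delta$ times an admissible function, so by Lemma~\ref{lem:equation} the corresponding two-point functions have locally square integrable gradients. Lemma~\ref{lem:trace} therefore applies, and gives
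\begin{align*}
\cJ_l&=-\int F_l\cdot\nabla\bigl(\phi\,G^0[\kappa_0,l,\psi^-]-\phi\,G^1[\kappa_0,l,\psi^+]\bigr)\\
&=-\int F_l\cdot\nabla\bigl(\phi\,G^0[\kappa_0,l,\psi^--\psi^+]\bigr)-\int F_l\cdot\nabla(\phi H),
\end{align*}
where $H=(G^0-G^1)[\kappa_0,l,\psi^+]$. The function $\psi^--\psi^+=-2\ii\sin(l\eta/2)\,\partial_\eta\psi^\delta$ is even and bounded by $C/\delta$, and its integral tends to $\ii l$. By \eqref{eq:limit} and weak convergence of the gradients, the first term on the last line tends to $-\int b_l\cdot\nabla(\phi h_l)$. It remains to show that
\begin{equation}\label{eq:remainder}
\int F_l\cdot\nabla(\phi H)\to0 .
\end{equation}

By \eqref{eq:one}, $|G^\theta[\kappa,l,\psi^+]|\le\norm{\kappa}_{L^1}$. Together with \eqref{eq:shift}, this shows that
\begin{equation}\label{eq:H}
|H|\le2,\qquad H=\eps\dvrg N\quad\text{with}\quad|N|\le C .
\end{equation}
In particular, $H\to0$ weak-$*$ in $L^\infty(Q)$. If $\mu$ is absolutely continuous, the integral in \eqref{eq:remainder} is $-\int\phi H\dvrg F_l$, and we are done.

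Otherwise $\Lambda$ is bounded. Since $\int HF_l\cdot\nabla\phi\to0$, we need only consider $\int\Phi\cdot\nabla H$ with $\Phi=\phi F_l$. This field is bounded, has bounded support, and its divergence is a finite measure. As $\nabla H$ is locally square integrable, by mollification it suffices to prove
\begin{equation}\label{eq:goal}
\Bigl|\int H\dvrg\Phi\Bigr|\le C\eps^{1/9}
\end{equation}
for all $\Phi\in C_c^\infty((0,T)\times B_R)$ with $\norm{\Phi}_\infty+\norm{\dvrg\Phi}_1\le1$.

Let $P=(2\pi|t|)^{-d/2}e^{-|x|^2/(2|t|)}\one_{t<0}$, so that $\cL P=-\delta_0$. For $0<r<1$ put $P_r=\chi(t/r^2,x/r)P$, where $\chi\in C_c^\infty(\R^{d+1})$ equals $1$ near the origin. Then $\cL P_r=S_r-\delta_0$ with $S_r\in C_c^\infty(\R^{d+1})$, and by scaling,
\[
\norm{P_r}_{L^1}\le Cr^2,\qquad\norm{\nabla P_r}_{L^1}\le Cr,\qquad\norm{\nabla S_r}_{L^1}\le C/r .
\]
The space-time convolution $\Psi=P_r*\dvrg\Phi$ restricts to an element of $C_c^\infty([0,T)\times\R^d)$. It satisfies
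\[
\dvrg\Phi=S_r*\dvrg\Phi-\cL\Psi,\qquad\norm{\Psi}_\infty+\norm{\nabla\Psi}_1\le Cr,\qquad\norm{\Psi}_1\le Cr^2 .
\]
By \eqref{eq:H}, $|\int H\,(S_r*\dvrg\Phi)|\le C\eps/r$. By \eqref{eq:crude} with $p=1$, and the bound $\cD\le C$ from Proposition~\ref{prop:uniform},
\[
\Bigl|\int H\,\cL\Psi\Bigr|\le\frac C\delta\Bigl(r+\frac{r^2}\eps\Bigr).
\]
Recalling that $\delta=\eps^{2/3}$ and choosing $r=\eps^{8/9}$, we obtain \eqref{eq:goal}.
\end{proof}

This proves Proposition~\ref{prop:kato}.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:scl} and~\ref{thm:ste}}\label{sec:proofs}

\begin{lemma}\label{lem:unique}
Under the hypotheses of either theorem, there is at most one generalized solution for given $u_\ini$, and it has the form $\one_{\xi<u}$. Entropy solutions of the SCL satisfy \eqref{eq:contraction}.
\end{lemma}

\begin{proof}
Note that $0\le h_0\le1$ and $|\int hb\,d\xi|\le\Lambda h_0$. Put $w_R=e^{-\jp{x/R}}$ for $R\ge1$, so that $|\nabla w_R|+|\Delta w_R|\le Cw_R/R$.

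Consider the SCL. By \eqref{eq:h1}, $\Lambda\in L^1(Q)+L^1_tL^\infty_x$. Testing \eqref{eq:kato} with $w_R$ times a cutoff in time and using Gronwall's inequality, we get
\[
\int h_0(t)w_R\,dx\le e^{C/R}\Bigl(\int h_\ini w_R\,dx+\frac CR\Bigr)\qquad\text{for a.e.\ }t.
\]
Letting $R\to\infty$ gives $\int h_0(t)\,dx\le\int h_\ini\,dx$, which includes \eqref{eq:contraction}.

Consider the STE, with $h_\ini=0$. By \eqref{eq:kato},
\[
\partial_th_0\le\tfrac12\Delta h_0-\dvrg\int hb\,d\xi+|V|h_0,
\]
with zero initial value. Mollify in $x$, multiply by the nonnegative function $(h_0*\rho^\lambda)w_1^2$ and integrate. Since $\ul{\nabla h_0}<\infty$, we can let $\lambda\to0$. For $v=h_0w_1$ and a.e.\ $t$, Young's inequality then gives
\[
\norm{v_t}_{L^2}^2+\frac12\int_0^t\norm{\nabla v}_{L^2}^2\le C\int_0^t\Bigl((1+\norm{\Lambda}_{L^\infty}^2)\norm{v}_{L^2}^2+\norm{V}_{L^p}\norm{v}_{L^{2p'}}^2\Bigr),
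\]
with norms in $x$. By the Gagliardo--Nirenberg inequality,
\[
C\norm{V}_{L^p}\norm{v}_{L^{2p'}}^2\le\tfrac12\norm{\nabla v}_{L^2}^2+C\norm{V}_{L^p}^{q_0}\norm{v}_{L^2}^2,\qquad q_0=\Bigl(1-\frac d{2p}\Bigr)^{-1}\le q .
\]
Gronwall's inequality yields $v=0$.

In both cases, equal initial data imply $f^1\bar f^2=0$ a.e. Taking $f^1=f^2$ shows that a generalized solution has values in $\{0,1\}$. Being monotone in $\xi$, it has the form $\one_{\xi<u}$. Taking two solutions and exchanging their roles gives uniqueness.
\end{proof}

The next lemma uses stochastic exponentials as multipliers, an idea from the linear theory (compare \cite{Maurelli}).

\begin{lemma}\label{lem:compact}
Let $F$ satisfy \eqref{eq:h1}--\eqref{eq:h2}, and let $u^n$ be as in Theorem~\ref{thm:scl}(ii), for either equation. Then every weak-$*$ limit point $f$ of $f^n=\one_{\xi<u^n}$ is a generalized solution with data $F$ and $u_\ini$.
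\end{lemma}

\begin{proof}
The limit $f$ is a kinetic function. Fix any trace $f^*$. The bound \eqref{eq:mass} is uniform in $n$. Along a subsequence there is therefore a random nonnegative measure $m$ such that $\int\varphi\,dm^n\to\int\varphi\,dm$ weakly in $L^2(\Omega)$, for every continuous $\varphi$ with compact support. We have $F^n_l\to F_l$ and, by \eqref{eq:fourier}, $b^n\to b$ locally in $L^2$. So all terms in \eqref{eq:kinetic} converge weakly in $L^2(\Omega)$, except possibly the one with $\gamma$ or $s$.

By density it is enough to take $\varphi=\phi(t,x)a(\xi)$. The remaining term is then $\sum_lX^n_l$, where
\[
X_l^n=\int f^{n*}\phi\,a_l\,d\xi\,d(\dvrg F^n_l),
\]
with $a_l=-e^{\ii l\xi}a'$ for the SCL and $a_l=\ii le^{\ii l\xi}a$ for the STE. Let $X_l$ be the same expression for $f^*$ and $F$. Since $|X^n_l|\le C\jp{l}^{-3}$, it suffices to show that $\E[ZX_l^n]\to\E[ZX_l]$ for fixed $l$ and for $Z$ in a total subset of $L^2(\F_T)$. We take
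\[
Z=\exp\Bigl(\int_0^Tc_t\cdot dW_t-\frac12\int_0^T|c_t|^2\,dt\Bigr),
\]
with $c$ bounded and deterministic.

Put $w^n=\E[Z\int f^na_l\,d\xi]$, and define $w$ likewise from $f$. Test the equation for $f^n$ with $\tilde\phi(t,x)a_l(\xi)$, multiply by $Z$ and take expectations. The stochastic integral contributes $\int w^nc\cdot\nabla\tilde\phi$, and the term with $m^n$ is controlled by \eqref{eq:mass}. Thus
\[
\Bigl|\int w^n(\cL+\nu_n\Delta)\tilde\phi\Bigr|\le C\bigl(\norm{\tilde\phi}_\infty+\norm{\nabla\tilde\phi}_2\bigr),
\]
with $C$ independent of $n$. By Lemma~\ref{lem:cacc}, $\nabla(\phi w^n)\to\nabla(\phi w)$ weakly in $L^2(Q)$. Lemma~\ref{lem:trace} with $Y=Z\phi a_l$ now gives
\[
\E[ZX^n_l]=-\int F_l^n\cdot\nabla(\phi w^n)\to-\int F_l\cdot\nabla(\phi w)=\E[ZX_l].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:scl} and~\ref{thm:ste}]
Uniqueness and \eqref{eq:contraction} are contained in Lemma~\ref{lem:unique}. For existence, extend $F$ by zero in time, and let $F^n$ and $u^n_\ini$ be mollifications in $(t,x)$ and in $x$. Then \eqref{eq:h1}--\eqref{eq:h2} hold uniformly, and \eqref{eq:h3} is preserved. For each path of $W$, solve the parabolic problem
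\[
\partial_tv+\dvrg\bigl(F^n(t,x+W_t,v)\bigr)=\tfrac1n\Delta v,\qquad v_{t=0}=u_\ini^n .
\]
For the STE, replace the second term by $b^n(t,x+W_t,v)\cdot\nabla v$. There is a unique bounded classical solution, and it is adapted. It takes values in $[0,1]$ by the maximum principle, for which \eqref{eq:h3} is used in the case of the SCL.

Put $u^n(t,x)=v(t,x-W_t)$. It\^o's formula for $\int\one_{\xi<v(t,x)}\varphi(t,x+W_t,\xi)\,dx\,d\xi$ shows that $u^n$ is an entropy solution with viscosity $1/n$ and $m^n=\frac1n|\nabla u^n|^2\delta_{\xi=u^n}$. Lemmas~\ref{lem:compact} and~\ref{lem:unique} then produce an entropy solution $u$.

Finally, let $u^n$ be any sequence as in (ii). By the same two lemmas, $f^n\to f=\one_{\xi<u}$ weak-$*$. Since $|u^n-u|=\int_0^1(f^n\bar f+\bar f^nf)\,d\xi$ and $f\bar f=0$, this implies \eqref{eq:convergence}.
\end{proof}

\begin{remark}
The proof of uniqueness uses neither \eqref{eq:h3} nor the assumption that $W$ generates the filtration.
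\end{remark}

\subsection{Proof of Proposition~\ref{prop:sharp}}

We use the mixing flows of Alberti, Crippa and Mazzucato \cite{ACM}, in the form given in \cite[Theorem~4.1]{BD}. On $[0,1]\times\mathbb T^2$ there are smooth divergence-free fields $v_j$ and smooth mean-zero solutions $\Theta_j$ of $\partial_t\Theta_j+v_j\cdot\nabla\Theta_j=0$, with $\Theta_j(1)=\Theta_{j+1}(0)$. At all times they satisfy
\begin{gather*}
\norm{v_j}_{C^{0,\alpha}}\le C5^{(\alpha-1)j},\qquad\norm{\Theta_j}_{L^2}=1,\qquad|\Theta_j|\le10,\\
|\nabla\Theta_j|\le C5^j,\qquad\norm{\Theta_j}_{\dot H^{-1}}\le C5^{-j}.
\end{gather*}

Run these flows one after another, for $j\ge1$, with the $j$-th rescaled to last a time $\tau_j=cj^{-2}25^{-j}$. Let $t_n=\sum_{j\le n}\tau_j$, and take $c$ so small that $t_\infty<T$. Call the resulting field $b$ and the resulting solution $\Theta$. Since $\alpha<2/q-1$,
\[
\int_0^{t_\infty}\norm{b}^q_{C^{0,\alpha}}\,dt\le C\sum_j\tau_j^{1-q}5^{(\alpha-1)jq}<\infty,\qquad\int_0^{t_\infty}\norm{\nabla\Theta}_{L^2}^2\,dt\le Cc .
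\]
So $b^n=b\one_{t<t_n}$ converges in $L^q_tC^{0,\alpha}_x$.

Let $u^n$ be the periodic solution of \eqref{eq:ste} with drift $b^n$ and initial value $\Theta(0)$. An affine change of the unknown brings its values into $[0,1]$. The mean $w=\E u^n$ solves $\partial_tw+b^n\cdot\nabla w=\frac12\Delta w$, so $\int_0^T\norm{\nabla w}_{L^2}^2\,dt\le1$. For $t<t_n$,
\[
\frac d{dt}\int w\Theta\,dx=-\frac12\int\nabla w\cdot\nabla\Theta\,dx .
\]
Hence $\E\int u^n(t_n)\Theta(t_n)\,dx\ge\frac12$ for all $n$, provided $c$ is small.

After time $t_n$, the solution is only translated by $W_t-W_{t_n}$. Let $\Theta^n(t)$ be the same translate of $\Theta(t_n)$. Then $\E\int u^n(t)\Theta^n(t)\,dx\ge\frac12$ for $t>t_\infty$. On the other hand, the $\dot H^{-1}$ bound shows that $\Theta^n\to0$ weak-$*$ in $L^\infty(\Omega\times(t_\infty,T)\times\mathbb T^2)$. Thus no subsequence of $u^n$ converges strongly.\qed

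\section{Application to the zero-noise limit}\label{sec:zero}

The flux in Theorem~\ref{thm:zero} satisfies \eqref{eq:h1}--\eqref{eq:h3}, with constant $\Lambda$ and $\mu=C\delta_0(dx)\,dt$. After rescaling $x$, Theorem~\ref{thm:scl} applies for every $\sigma>0$. In this section $F_0$ again means $\min(F_-,F_+)$.

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Let $F^n=(1-\vartheta(nx))F_-+\vartheta(nx)F_+$, where $\vartheta$ increases smoothly from $0$ to $1$ on $[-1,1]$. Let $u^{n,\sigma}$ be the corresponding entropy solution. By Theorem~\ref{thm:scl}(ii), we can choose $n=n(\sigma)\to\infty$ so that $u^{n,\sigma}-u^\sigma\to0$ in the sense of \eqref{eq:convergence}. By bounded convergence, it suffices to show that, a.s.,
\[
v^\sigma(t,x)\coloneqq u^{n,\sigma}(t,x+\sigma W_t)\to\partial_xU\qquad\text{in }L^1_\loc .
\]
We fix a path and put $r=1/n+\sigma\max_{[0,T]}|W|$, which tends to $0$.

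By Theorem~\ref{thm:scl}(ii) again, $v^\sigma$ is the vanishing viscosity limit for the flux $F^n(x+\sigma W_t,\cdot)$, which is smooth in $x$. So $v^\sigma=\partial_xU^\sigma$, where $U^\sigma$ is the viscosity solution of
\[
\partial_tU^\sigma+F^n(x+\sigma W_t,\partial_xU^\sigma)=0,\qquad U^\sigma(0,x)=\int_0^xu_\ini .
\]
Put $L^\sigma(t,x,v)=\max_{\xi\in[0,1]}(F^n(x+\sigma W_t,\xi)-\xi v)$. By concavity, the Hamiltonian equals $\min_{|v|\le M}(\xi v+L^\sigma(t,x,v))$ for $\xi\in[0,1]$. The standard control representation \cite{BCD} shows that $U^\sigma$ is given by \eqref{eq:value} with $L^\sigma$ in place of $L$. Note that
\begin{equation}\label{eq:L}
L^\sigma(t,x,v)\ge L(0,v),\qquad L^\sigma(t,x,v)=L(x,v)\quad\text{for }|x|\ge r .
\end{equation}
On $\{\pm x>r\}$, $v^\sigma$ is an entropy solution for the strictly concave flux $F_\pm$. By Tartar's theorem \cite{Tartar}, $(v^\sigma)$ is precompact in $L^1_\loc$ as $\sigma\to0$. It is therefore enough to prove that $U^\sigma\to U$ pointwise.

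\emph{Upper bound.} Along a subsequence, maximizing paths $y^\sigma$ converge uniformly to some $y$, and their derivatives converge weak-$*$. For $a>0$, let $L_a(x,v)$ be $L(0,v)$ for $|x|\le a$ and $L(x,v)$ otherwise. This function is lower semicontinuous and convex in $v$, and $L^\sigma\ge L_a$ once $r\le a$. Hence
\[
\liminf_{\sigma\to0}\int_0^tL^\sigma(\cdot,y^\sigma,\dot y^\sigma)\ge\int_0^tL_a(y,\dot y).
\]
Since $L_a\uparrow L$ as $a\downarrow0$, we get $\limsup U^\sigma\le U$.

\emph{Lower bound.} Let $y$ be a competitor in \eqref{eq:value}. On the set where $y\ne0$, its cost for $L^\sigma$ converges to its cost for $L$, by \eqref{eq:L}. We may thus assume that $y$ has a first zero $t_1$ and a last zero $t_2>t_1$. Let $\xi_*\in(0,1)$ maximize $F_0$, and put $A_*=F_0(\xi_*)=L(0,0)$. By Jensen's inequality,
\[
\int_{t_1}^{t_2}L(y,\dot y)\ge\int_{t_1}^{t_2}L(0,\dot y)\ge(t_2-t_1)A_* .
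\]
We shall find a path $z$ on $[t_1,t_2]$ with $|z|\le r$ and $|\dot z|\le M$, whose cost for $L^\sigma$ is $(t_2-t_1)A_*+O(r)$. It can be joined to $0$ at both ends at an extra cost $O(r)$. Substituting it for $y$ on $[t_1,t_2]$ then gives $\liminf U^\sigma\ge U$.

If $F_+(\xi_*)<F_-(\xi_*)$, then $\xi_*$ maximizes $F_+$, and we take $z\equiv r$. If the opposite inequality holds, we take $z\equiv-r$. Otherwise $F_\pm(\xi_*)=A_*$ and $F_-'(\xi_*)F_+'(\xi_*)\le0$. In this case we solve
\[
\dot z=\partial_\xi F^n(z+\sigma W_t,\xi_*).
\]
We solve forward from $z(t_1)=0$ if $F_-'(\xi_*)\ge0\ge F_+'(\xi_*)$, and backward from $z(t_2)=0$ if not. Either way, $z$ stays in $[-r,r]$. By concavity, the maximum defining $L^\sigma(t,z,\dot z)$ is attained at $\xi_*$. Hence $L^\sigma(t,z,\dot z)=A_*-\xi_*\dot z$, and $z$ has the required cost.
\end{proof}

\begin{remark}\label{rem:viscosity}
Let $F_+(\xi)=F_-(1-\xi)$, where $F_-$ attains its maximum $J$ at some $a>\frac12$. Then $A_*<J$. Take $u_\ini=a$ for $x<0$ and $u_\ini=1-a$ for $x>0$.

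The deterministic equation with viscosity $\nu$ has a stationary solution which equals $a$ for $x\le0$ and solves $\nu u'=F_+(u)-J$ for $x>0$. It converges to $u_\ini$ as $\nu\to0$, so $u_\ini$ is a stationary vanishing viscosity solution.

In \eqref{eq:value}, we have $U(t,x)=U(0,x)-Jt$ for $|x|>Mt$, while the path $y\equiv0$ gives $U(t,0)\ge-A_*t>-Jt$. The zero-noise limit is therefore not stationary.
\end{remark}

\appendix

\section{A Caccioppoli-type inequality}\label{app}

The following standard estimate is stated in the form used above. It is essential that $N$ appears to the first power.

\begin{lemma}\label{lem:cacc}
Let $0\le\nu\le1$, and let $G\colon Q\to\mathbb C$ be measurable with $|G|\le C_0$. Suppose that
\[
\Bigl|\int G\,(\cL+\nu\Delta)\phi\Bigr|\le a\norm{\nabla\phi}_2+N\norm{\phi}_\infty
\]
for all $z\in\R^d$ and all complex-valued $\phi\in C_c^\infty((0,T)\times B_3(z))$. Then
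\[
\ul{\nabla G}^2\le C(d,T,C_0)\,(1+a^2+N).
\]
\end{lemma}

\begin{proof}
Take cutoffs $\vartheta\in C_c^\infty(B_2(z))$ and $\chi\in C_c^\infty(0,T)$ with values in $[0,1]$, such that $\vartheta=1$ on $B_1(z)$, $|\nabla\vartheta|\le2$ and $\int|\chi'|\le2$. Let $G^\lambda=G*\rho^\lambda$, where $\rho^\lambda$ is now an even mollifier in $(t,x)$ and $\lambda$ is small. For $\phi=(\chi\vartheta^2\overline{G^\lambda})*\rho^\lambda$, with the bar denoting complex conjugation, the real part of the integral is
\[
\frac12\int\chi'\vartheta^2|G^\lambda|^2-\Bigl(\frac12+\nu\Bigr)\Bigl(X^2+2\operatorname{Re}\int\chi\vartheta\,\overline{G^\lambda}\,\nabla\vartheta\cdot\nabla G^\lambda\Bigr),
\]
where $X^2=\int\chi\vartheta^2|\nabla G^\lambda|^2$. Since $\norm{\phi}_\infty\le C_0$ and $\norm{\nabla\phi}_2\le C+X$, we get
\[
X^2\le C\bigl((1+a)(1+X)+N\bigr).
\]
Hence $X^2\le C(1+a^2+N)$. Let $\lambda\to0$ and then $\chi\uparrow1$.
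\end{proof}

\begin{thebibliography}{99}

\bibitem{AMG} Adimurthi, S.~Mishra and G.~D. Veerappa Gowda. Optimal entropy solutions for conservation laws with discontinuous flux-functions. \emph{J. Hyperbolic Differ. Equ.} 2, 2005.

\bibitem{ACM} G.~Alberti, G.~Crippa and A.~L. Mazzucato. Exponential self-similar mixing by incompressible flows. \emph{J. Amer. Math. Soc.} 32, 2019.

\bibitem{AKR} B.~Andreianov, K.~H. Karlsen and N.~H. Risebro. A theory of $L^1$-dissipative solvers for scalar conservation laws with discontinuous flux. \emph{Arch. Ration. Mech. Anal.} 201, 2011.

\bibitem{AF0} S.~Attanasio and F.~Flandoli. Zero-noise solutions of linear transport equations without uniqueness: an example. \emph{C. R. Math. Acad. Sci. Paris} 347, 2009.

\bibitem{AF} S.~Attanasio and F.~Flandoli. Renormalized solutions for stochastic transport equations and the regularization by bilinear multiplicative noise. \emph{Comm. Partial Differential Equations} 36, 2011.

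\bibitem{BCD} M.~Bardi and I.~Capuzzo-Dolcetta. \emph{Optimal Control and Viscosity Solutions of Hamilton--Jacobi--Bellman Equations}. Birkh\"auser, 1997.

\bibitem{BBC} G.~Barles, A.~Briani and E.~Chasseigne. A Bellman approach for two-domains optimal control problems in $\R^N$. \emph{ESAIM Control Optim. Calc. Var.} 19, 2013.

\bibitem{BFGM} L.~Beck, F.~Flandoli, M.~Gubinelli and M.~Maurelli. Stochastic ODEs and stochastic linear PDEs with critical drift: regularity, duality and uniqueness. \emph{Electron. J. Probab.} 24, 2019.

\bibitem{BD} E.~Bru\`e and C.~De Lellis. Anomalous dissipation for the forced 3D Navier--Stokes equations. \emph{Comm. Math. Phys.} 400, 2023. arXiv:2207.06301.

\bibitem{CCS} M.~Colombo, G.~Crippa and M.~Sorella. Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence. \emph{Ann. PDE} 9, 2023.

\bibitem{CDDG} G.~Crasta, V.~De Cicco, G.~De Philippis and F.~Ghiraldin. Structure of solutions of multidimensional conservation laws with discontinuous flux and applications to uniqueness. \emph{Arch. Ration. Mech. Anal.} 221, 2016.

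\bibitem{Dalibard} A.-L. Dalibard. Kinetic formulation for heterogeneous scalar conservation laws. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 23, 2006.

\bibitem{DV} A.~Debussche and J.~Vovelle. Scalar conservation laws with stochastic forcing. \emph{J. Funct. Anal.} 259, 2010.

\bibitem{Depauw} N.~Depauw. Non unicit\'e des solutions born\'ees pour un champ de vecteurs BV en dehors d'un hyperplan. \emph{C. R. Math. Acad. Sci. Paris} 337, 2003.

\bibitem{DiPerna} R.~J. DiPerna. Measure-valued solutions to conservation laws. \emph{Arch. Ration. Mech. Anal.} 88, 1985.

\bibitem{DL} R.~J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} 98, 1989.

\bibitem{FGP} F.~Flandoli, M.~Gubinelli and E.~Priola. Well-posedness of the transport equation by stochastic perturbation. \emph{Invent. Math.} 180, 2010.

\bibitem{GM} B.~Gess and M.~Maurelli. Well-posedness by noise for scalar conservation laws. \emph{Comm. Partial Differential Equations} 43, 2018. arXiv:1701.05393.

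\bibitem{GS} B.~Gess and S.~Smith. Stochastic continuity equations with conservative noise. \emph{J. Math. Pures Appl.} 128, 2019.

\bibitem{IM} C.~Imbert and R.~Monneau. Flux-limited solutions for quasi-convex Hamilton--Jacobi equations on networks. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 50, 2017.

\bibitem{Kruzhkov} S.~N. Kruzhkov. First order quasilinear equations in several independent variables. \emph{Math. USSR-Sb.} 10, 1970.

\bibitem{LBL} C.~Le Bris and P.-L. Lions. Existence and uniqueness of solutions to Fokker--Planck type equations with irregular coefficients. \emph{Comm. Partial Differential Equations} 33, 2008.

\bibitem{LPT} P.-L. Lions, B.~Perthame and E.~Tadmor. A kinetic formulation of multidimensional scalar conservation laws and related equations. \emph{J. Amer. Math. Soc.} 7, 1994.

\bibitem{Maurelli} M.~Maurelli. Wiener chaos and uniqueness for stochastic transport equation. \emph{C. R. Math. Acad. Sci. Paris} 349, 2011.

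\bibitem{Mitrovic} D.~Mitrovi\'c. Multidimensional scalar conservation laws with discontinuous flux: well-posedness without non-degeneracy. arXiv:2607.17310, 2026.

\bibitem{Orke} M.~C. {\O}rke. Stochastic flows for H\"older drifts and transport/continuity equations with noise. arXiv:2501.01759, 2025.

\bibitem{Tartar} L.~Tartar. Compensated compactness and applications to partial differential equations. In \emph{Nonlinear Analysis and Mechanics: Heriot--Watt Symposium, Vol.~IV}. Pitman, 1979.

\end{thebibliography}

\end{document}
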